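\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\wh}{\widehat}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\pw}{\mathbf{e}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stein's square function via an obstacle problem]{Bounds for Stein's square function via an obstacle problem}
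\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the $L^p(\R^n)$ bounds of Gan, Oh and Wu for Stein's square function. It covers the whole conjectured range $p\geq 2$, and it rests on one obstacle problem and one Gaussian identity.
\end{abstract}

\maketitle

\section{Introduction}

For a Schwartz function $f$ on $\R^n$, consider the Bochner-Riesz means
\begin{equation}
    T_t^{\la}f(x):=(2\pi)^{-n}\int_{\R^n}\Big(1-\frac{|\xi|^2}{t^2}\Big)_{+}^{\la}\wh{f}(\xi)e^{ix\cdot\xi}\,d\xi
\end{equation}
together with Stein's square function
\begin{equation}
    G^{\la}f(x):=\Big(\int_{0}^{\infty}\Big|\frac{\partial}{\partial t}T_t^{\la}f(x)\Big|^2\,t\,dt\Big)^{1/2}.
\end{equation}
We prove the following estimate.

\begin{theorem}\label{main}
Let $n\geq 2$ and $2\leq p<\infty$. Then
\begin{equation}
    \|G^{\la}f\|_{L^p(\R^n)}\leq C_{n,p,\la}\|f\|_{L^p(\R^n)}\qquad\text{for}\quad \la>\max\Big\{\frac12,\ \frac n2-\frac np\Big\}.
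\end{equation}
\end{theorem}

The main theorem of Gan, Oh and Wu \cite[Theorem 1.1]{GOW} is this inequality for $n\geq3$, $p>p_n$ and $\la>\frac n2-\frac np$, where $p_n$ is the restriction exponent of Hickman and Zahl \cite{HZ}. Since $p_n\geq\frac{2n}{n-1}$, one has $\frac n2-\frac np>\frac12$ in that range. Thus Theorem \ref{main} contains their theorem.

The operator $G^\la$ goes back to Stein's work \cite{Stein58} on the summability of multiple Fourier series. Carbery \cite{Carbery83} settled the case $n=2$. In higher dimensions, partial ranges were obtained in \cite{Christ}, \cite{Seeger}, \cite{LRS}, \cite{Lee}, \cite{GJW} and \cite{GOW}. In October 2026, OpenAI \cite{OAI} released a proof of the local smoothing conjecture for the wave equation in every dimension; see \cite{Wang} for an exposition. Local smoothing implies Theorem \ref{main} by H\"older's inequality in time and standard reductions. So the range above is not new, and the purpose of this paper is to give a simpler proof.

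\subsection{Applications}

By \cite{CGT} and \cite{Carbery85}, Theorem \ref{main} yields $L^p$ bounds for radial multipliers and for their maximal operators. In particular, $\sup_{t>0}|T^\la_tf|$ is bounded on $L^p$ when $2\leq p<\infty$ and $\la>\max\{0,\frac{n-1}2-\frac np\}$. Further consequences are collected in \cite[Section 1.1]{GOW}.

\subsection{An outline of the main ideas}

The argument in \cite{GOW} combines broad norms, vector-valued decoupling, two nested polynomial partitioning algorithms, transverse equidistribution and the nested polynomial Wolff axioms. We use none of these, and we do not induct on scales.

Our starting point is \cite{OAI}. In that work, a Gaussian transform lifts a wave to a space with additional complex variables, one of which is an auxiliary time. The lift carries a positive conserved current that pairs with the quaternionic Hessian. One then solves a smooth Dirichlet problem for the quaternionic Monge-Amp\`ere equation, with a large rank-one background term, on each member of a moving family of domains. The energy of the solution is shown to be almost superharmonic in the three time variables, by differentiating it twice and estimating the flux through the moving boundary. (This description follows the statements from \cite{OAI} reproduced in \cite[Section 3]{Temur}. We have not compared our argument with the full text of \cite{OAI} or \cite{Wang}.)

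We take three ideas from \cite{OAI}: the quaternionic Hessian, the Gaussian lift, and the logarithmic comparison for superharmonic functions of three time variables. In particular, Lemma \ref{identity} is a Schr\"odinger counterpart of the conservation law found there. The simplification comes from the following two changes.

First, $G^\la$ is an $L^2$ norm in $t$. By Plancherel's theorem we may therefore replace the wave equation by the Schr\"odinger equation (compare \cite{LRS}), and we only need weights that do not depend on time. This removes the light cone from the problem.

Second, we replace the family of Dirichlet problems and their energies by a single envelope, for which no regularity theory is needed. Let $E\subset\Z^n$ be finite and $\La\geq1$. On $\R^n\times\ZC^n$ we start from a function $g(x,\zeta)$, essentially $\log(1+|\zeta|^2)$, and lower it by $\La$ near $E\times\{0\}$. Let $v$ be the largest function below this obstacle whose quaternionic Hessian is nonnegative. One integration by parts shows that $v$ still touches $g$ above every point $x$ outside a set $\Om$ of measure $O(\La^n\#E)$. On the other hand, if $U_{t,\tau}$ is the lift of a Schr\"odinger solution, then $\int v|U_{t,\tau}|^2$ is subharmonic in $(t,\tau)\in\R\times\ZC$. Since a line in $\R^3$ is polar only by a logarithm, it follows that a solution starting outside $\Om$ has, on average in time and up to logarithms, at most a fraction $\La^{-1}$ of its mass on $E$. Summing over dyadic $\La$ gives the theorem.

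Only textbook facts are used without proof. Besides $\mathrm{Pf}^2=\det$ and Rademacher's theorem, they come from classical potential theory \cite{AG} and real-variable harmonic analysis \cite{Stein93}.

\medskip

\noindent{\bf Organization of the paper.} Section 2 reduces Theorem \ref{main} to an $L^2$ estimate outside an exceptional set. Section 3 introduces the Hessian, and Section 4 constructs the exceptional set. The Gaussian identity is in Section 5, and Section 6 completes the proof. The routine passage from the Schr\"odinger equation to $G^\la$ is written out in Appendix A.

\medskip

\noindent{\bf Notation.}

\noindent$\bullet$ $a\lesssim b$ means $a\leq Cb$. The constant may depend on $n,p,\la,\e$ and on fixed cutoff functions, but never on $R$, $\La$, $E$ or $f$.

\noindent$\bullet$ $\wh f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$ and $D=-i\nabla_x$. The dot product on $\ZC^n$ is bilinear.

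\noindent$\bullet$ Points of $\R^n\times\ZC^n=\R^{3n}$ are written $X=(x,\zeta)$, with $\zeta=y+iz$. The real Hessian in $X$ is $\nabla^2$.

\noindent$\bullet$ For $a\in\Z^n$, $B_a$ is the ball in $\R^{3n}$ with center $(a,0)$ and radius $1/4$.

\noindent$\bullet$ $\gamma(p):=\max\{0,\frac{n-1}2-\frac np\}$. The condition in Theorem \ref{main} reads $\la>\frac12+\gamma(p)$.

\section{General statement}

Fix $\vp\in C_c^\infty(\R^n)$ that equals $1$ for $|\xi|\leq3$ and vanishes for $|\xi|\geq4$.

\begin{definition}[Schr\"odinger square function]
For $R\geq2$, set
\begin{equation}\label{defS}
    u(x,t):=e^{it\Delta/2}\vp(D)f(x),\qquad S_Rf(x):=\Big(\frac1R\int_{-R}^R|u(x,t)|^2\,dt\Big)^{1/2}.
\end{equation}
\end{definition}

The next lemma is of a standard kind. Its proof is in Appendix A.

\begin{lemma}\label{reduction}
Let $2<p<\infty$. Suppose that for all $\e>0$ and $R\geq2$,
\begin{equation}\label{Sbound}
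    \|S_Rf\|_{p}\lesssim R^{\gamma(p)+\e}\|f\|_{p}.
\end{equation}
Then $G^\la$ is bounded on $L^p$ for every $\la>\frac12+\gamma(p)$.
\end{lemma}

We will obtain \eqref{Sbound} from the following $L^2$ estimate.

\begin{theorem}[Exceptional set estimate]\label{exceptional}
Let $R\geq2$, $\La\geq1$, and let $E\subset\Z^n$ be finite. There is an open set $\Om\subset\R^n$ with $|\Om|\lesssim\La^n\#E$ such that
\begin{equation}\label{key}
    \sum_{a\in E}S_Rf(a)^2\lesssim\frac{(\log R)^2}{\La}\,\|f\|_2^2
\end{equation}
for every compactly supported $f\in L^2(\R^n)$ that vanishes on $\Om$. When $\La=1$ one may take $\Om=\varnothing$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{exceptional} implying Theorem \ref{main}]
For $p=2$, Theorem \ref{main} follows from Plancherel's theorem. By Lemma \ref{reduction}, it remains to prove \eqref{Sbound}.

Let $2<p<\infty$, $\|f\|_p=1$, and let $E\subset\Z^n$ be finite. Put $m=\lceil\log_2R\rceil$. For $0\leq j<m$, let $\Om_j$ be the set given by Theorem \ref{exceptional} for $\La=2^j$, with $\Om_0=\varnothing$. Let $\Om_m$ be the $8R$-neighborhood of $E$. Then $|\Om_j|\lesssim2^{jn}\#E$ for all $0\leq j\leq m$.

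Partition $\Om_m$ into sets $A_1,\dots,A_m$, placing $x$ in $A_j$ when $j$ is the least index with $x\in\Om_j$. Thus $A_j\subset\Om_j\setminus\Om_{j-1}$. By \eqref{key} with $\La=2^{j-1}$ and H\"older's inequality,
\[
    \|S_R(f\Id_{A_j})\|_{\ell^2(E)}\lesssim(\log R)\,2^{-j/2}\,(2^{jn}\#E)^{\frac12-\frac1p}\lesssim(\log R)\,R^{\gamma(p)}(\#E)^{\frac12-\frac1p}.
\]
For $|t|\leq R$ and $|x|\geq8R$, integration by parts shows that the kernel of $e^{it\Delta/2}\vp(D)$ is $O(|x|^{-n-1})$. Hence for $a\in E$,
\[
    S_R(f\Id_{\R^n\setminus\Om_m})(a)\lesssim\int|f(x)|(1+|x-a|)^{-n-1}\,dx.
\]
The right side has $\ell^p(\Z^n)$ norm $O(1)$, so its $\ell^2(E)$ norm is $O((\#E)^{\frac12-\frac1p})$. Adding the $m+1$ pieces gives
\[
    \|S_Rf\|_{\ell^2(E)}\lesssim(\log R)^2R^{\gamma(p)}(\#E)^{\frac12-\frac1p}.
\]

Apply this to the finite subsets $E$ of $\{a\in\Z^n:S_Rf(a)>\theta\}$, where $\theta>0$. It shows that $S_R$ maps $L^p(\R^n)$ to $\ell^{p,\infty}(\Z^n)$ with bound $O((\log R)^2R^{\gamma(p)})$. This holds for every $2<p<\infty$, and $\gamma$ is continuous. So Marcinkiewicz interpolation between two exponents close to $p$ gives $\|S_Rf\|_{\ell^p(\Z^n)}\lesssim R^{\gamma(p)+\e}\|f\|_p$. Applying this to $f(\cdot+x)$ and integrating the $p$-th power over $x\in[0,1]^n$ proves \eqref{Sbound}.
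\end{proof}

\section{The quaternionic Hessian}

Consider the following two column vectors, each made of $2n$ constant-coefficient vector fields on $\R^{3n}$:
\begin{equation}
    P:=\begin{pmatrix}\nabla_x\\ \nabla_y+i\nabla_z\end{pmatrix},\qquad
    Q:=\begin{pmatrix}\nabla_y-i\nabla_z\\ -\nabla_x\end{pmatrix}.
\end{equation}

\begin{definition}[Hessian]
For $1\leq\mu,\nu\leq2n$ let $H_{\mu\nu}:=P_\mu\bar P_\nu+Q_\mu\bar Q_\nu$. For a real function $v$, let $Hv$ be the Hermitian matrix $(H_{\mu\nu}v)$. We call $v$ ``psh'' if it is continuous and $Hv\geq0$ in the sense of distributions.
\end{definition}

This is the quaternionic Hessian of Alesker \cite{Alesker}, written as a complex matrix, for functions that depend on three of the four real coordinates of each quaternion. No quaternions will be needed.

\subsection{Basic properties}

A continuous $v$ is psh exactly when $\tr(A\,Hv)\geq0$ for every constant positive definite Hermitian matrix $A$. If we replace $\nabla$ by a real vector $K\in\R^{3n}$, the operator $\tr(AH)$ becomes $P(K)^*AP(K)+Q(K)^*AQ(K)$. This is a real positive definite quadratic form in $K$, so $\tr(AH)$ is the Laplacian in suitable linear coordinates. Therefore psh functions inherit the following properties of subharmonic functions. Being psh is a local condition. It is preserved by translations, convex combinations and finite maxima, and by any supremum that is finite and continuous.

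Direct computation gives
\begin{equation}\label{Hfacts}
    \tr Hv=2\Delta v,\qquad H|X-X_0|^2=6I.
\end{equation}
In particular, psh functions are subharmonic. If $v$ depends only on $\zeta$, then $Hv$ is block diagonal, and its blocks are $4(\partial_{\zeta_j}\partial_{\bar\zeta_l}v)_{j,l}$ and the conjugate of this matrix. Hence the function
\begin{equation}\label{defg}
    g(X):=\log(1+|\zeta|^2)+R^{-2}|\zeta|^2
\end{equation}
satisfies
\begin{equation}\label{gfacts}
    Hg\geq4\big((1+|\zeta|^2)^{-2}+R^{-2}\big)I,\qquad|\nabla^2g|\lesssim1.
\end{equation}

\subsection{The Monge-Amp\`ere operator}

Let $J=\big(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\big)$. Then $J\bar P=Q$ and $J\bar Q=-P$, so the matrix
\[
    (Hv)J^{\mathsf T}=\big((P_\mu Q_\nu-Q_\mu P_\nu)v\big)_{\mu,\nu}
\]
is skew-symmetric. Let $\MA(v)$ be its Pfaffian. This is a homogeneous polynomial of degree $n$ in $\nabla^2v$, and
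\begin{equation}\label{pf}
    \MA(v)^2=\det Hv.
\end{equation}
The divergence structure of $\MA$ is known \cite{Alesker}. We recall its proof, in the language of forms used in \cite{AV} and \cite{WanWang}.

\begin{lemma}[Conservation of mass]\label{mass}
If $V\in C^{1,1}(\R^{3n})$ is real and compactly supported, then
\[
    \int_{\R^{3n}}\big(\MA(g)-\MA(g-V)\big)=0.
\]
\end{lemma}

\begin{proof}
By mollification and dominated convergence we may assume that $V$ is smooth. We work with functions taking values in the exterior algebra on generators $e_1,\dots,e_{2n}$. The operator $d:=\sum_\mu e_\mu\wedge P_\mu$ obeys the graded Leibniz rule, and $d^2=0$. For smooth $v$, put $\theta_v:=\sum_\nu(Q_\nu v)e_\nu$ and $\om_v:=d\theta_v$. Then $d\om_v=0$, and $\om_v^n=n!\,\MA(v)\,e_1\wedge\dots\wedge e_{2n}$ by the definition of the Pfaffian. Now
\[
    \om_g^n-\om_{g-V}^n=\om_V\wedge\sum_{j=0}^{n-1}\om_g^j\wedge\om_{g-V}^{n-1-j}
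    =d\Big(\theta_V\wedge\sum_{j=0}^{n-1}\om_g^j\wedge\om_{g-V}^{n-1-j}\Big).
\]
The coefficient of the last expression is a sum of derivatives of compactly supported functions, so its integral vanishes.
\end{proof}

\section{The obstacle problem}

In this section we construct the exceptional set. Steps 1 and 3 below adapt classical arguments for plurisubharmonic envelopes, due to Bedford and Taylor \cite{BT}; see Berman \cite{Berman} for the version with an obstacle.

\begin{proposition}\label{obstacle}
Let $R\geq2$, $\La\geq1$, and let $E\subset\Z^n$ be finite. There exist a compactly supported function $V\in C^{1,1}(\R^{3n})$ and an open set $\Om\subset\R^n$ such that:
\begin{enumerate}
    \item[(a)] $g-V$ is psh;
    \item[(b)] $V\geq0$ everywhere, and $V\geq\La$ on $B_a$ for every $a\in E$;
    \item[(c)] $|\Om|\lesssim\La^n\#E$;
    \item[(d)] $\int V(X)\,(1+|X-(x',0)|)^{-3n-3}\,dX\lesssim1$ for every $x'\in\R^n\setminus\Om$.
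\end{enumerate}
\end{proposition}

\begin{proof}
Choose a smooth $b:\R^{3n}\to[0,1]$ that equals $1$ on $\bigcup_{a\in E}B_a$, is supported in $\bigcup_{a\in E}2B_a$, and satisfies $|\nabla^2b|\lesssim1$. Call $w$ a \emph{competitor} if $w$ is psh on $\R^{3n}$ and $w\leq g-\La b$. Define
\[
    v:=\sup\{w:\ w\text{ is a competitor}\},\qquad V:=g-v.
\]
Since $g-\La$ is a competitor, we have $\La b\leq V\leq\La$. This gives (b).

\smallskip

\noindent\textit{Step 1: $v$ is psh and $|\nabla^2v|\lesssim\La$.}
The second derivatives of $g-\La b$ are $O(\La)$. So if $w_1,w_2$ are competitors and $Y\in\R^{3n}$, then
\[
    \tfrac12\big(w_1(\cdot+Y)+w_2(\cdot-Y)\big)-C\La|Y|^2
\]
is again a competitor. Taking suprema over $w_1$ and $w_2$, we get
\[
    \tfrac12\big(v(X+Y)+v(X-Y)\big)\leq v(X)+C\La|Y|^2.
\]
Thus $v-C\La|X|^2$ is midpoint concave. Being locally bounded, it is concave and continuous. So $v$ is a continuous supremum of psh functions, which proves (a). In the sense of distributions we now have both $\nabla^2v\leq2C\La I$ and $\Delta v\geq0$. The nonnegative matrix $2C\La I-\nabla^2v$ therefore has trace $O(\La)$, and so $\|\nabla^2v\|_\infty\lesssim\La$. Hence $\nabla v$ is Lipschitz, and $v$ has a second order Taylor expansion almost everywhere by Rademacher's theorem.

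\smallskip

\noindent\textit{Step 2: $V$ has compact support.}
By \eqref{Hfacts} and \eqref{gfacts}, the function $g-\frac12R^{-2}|X-X_0|^2$ is psh. It is a competitor as soon as the distance from $X_0$ to $\supp b$ exceeds $R\sqrt{2\La}$. For such $X_0$ we get $V(X_0)=0$.

\smallskip

\noindent\textit{Step 3: $\MA(v)=0$ almost everywhere on $\{V>\La b\}$.}
Suppose not. By \eqref{pf} and $Hv\geq0$, there is then a point $X_0$ with $V(X_0)>\La b(X_0)$ at which $v$ has a second order Taylor polynomial $T$ with $HT>0$. Fix $\e>0$ so small that
\[
    w:=T+\e\big(\tfrac12\rho^2-|X-X_0|^2\big)
\]
is psh; this condition does not involve $\rho$. If $\rho>0$ is small enough, then $w<v$ near the sphere $|X-X_0|=\rho$, and $w<g-\La b$ inside it. The function equal to $\max\{v,w\}$ inside the sphere and to $v$ elsewhere is then a competitor. It exceeds $v$ at $X_0$, which is impossible.

\smallskip

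\noindent\textit{Step 4: the exceptional set.}
Since $V\geq0$, the Lipschitz map $\nabla V$ vanishes on $\{V=0\}$. So $\nabla^2V=0$, and hence $\MA(v)=\MA(g)$, almost everywhere on that set. By Lemma \ref{mass}, Step 3 and Step 1,
\[
    \Big|\int_{\{V>0\}}\MA(g)\Big|=\Big|\int_{\{V>0\}}\MA(v)\Big|\leq\int_{\{b>0\}}|\MA(v)|\lesssim\La^n\#E.
\]
By \eqref{gfacts} and \eqref{pf}, the continuous function $\MA(g)$ is real and never zero, so it has constant sign. Moreover $|\MA(g)|\gtrsim1$ where $|\zeta|\leq1$. It follows that the open set
\[
    \Om:=\{x\in\R^n:\ V(x,\zeta)>0\text{ for all }|\zeta|\leq1\}
\]
satisfies (c).

Finally, let $x'\notin\Om$. Then $V(X')=0$ at some point $X'=(x',\zeta')$ with $|\zeta'|\leq1$. Since $\Delta V\leq\Delta g\lesssim1$, the function $V-C|X-X'|^2$ is superharmonic, and it vanishes at $X'$. The mean value inequality gives $\int_{|X-X'|<\rho}V\lesssim\rho^{3n+2}$ for all $\rho>0$. As $V\geq0$, summing over dyadic $\rho\geq1$ proves (d).
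\end{proof}

\section{Lifting the Schr\"odinger flow}

Let $h$ be a function on $\R^n$ with $\wh h\in C_c^\infty$. For $t\in\R$ and $\tau\in\ZC\setminus\{0\}$, write $s=|\tau|$ and define
\begin{equation}\label{lift}
    U_{t,\tau}(x,\zeta):=\frac{(\pi s)^{-n/2}}{(2\pi)^n}\int_{\R^n}\exp\Big(ix\cdot\xi-\frac{it|\xi|^2}{2}-\frac{|\zeta-\tau\xi|^2}{2s}\Big)\wh h(\xi)\,d\xi.
\end{equation}
This is a Schwartz function of $X$ that depends smoothly on $(t,\tau)$. Plancherel's theorem in $x$ and a Gaussian integral in $\zeta$ give
\begin{equation}\label{moments}
    \int|U_{t,\tau}|^2=\|h\|_2^2,\qquad\int|\zeta|^2|U_{t,\tau}|^2=s^2\|\nabla h\|_2^2+ns\|h\|_2^2.
\end{equation}
Let $\Delta_{t,\tau}$ denote the Laplacian in the three real variables $(t,\re\tau,\im\tau)$.

\begin{lemma}[Gaussian identity]\label{identity}
Write $U=U_{t,\tau}$ and $W=\zeta/\tau$. Define the $\ZC^{2n}$-valued function $\chi=(\alpha,\beta)$ by
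\[
    \alpha:=(D+\bar W)U,\qquad\beta:=\frac{i\tau}{s}(D+W)U.
\]
Then
\begin{equation}\label{id}
    8\Delta_{t,\tau}|U|^2=\sum_{\mu,\nu}H_{\mu\nu}(\bar\chi_\mu\chi_\nu).
\end{equation}
\end{lemma}

\begin{proof}
We compare the Fourier transforms in $X$ of the two sides. Fix $k\in\R^n$ and $\ka\in\ZC^n$, and let $\pw(X)=\exp(-ik\cdot x-i\re(\bar\ka\cdot\zeta))$. On $\pw$, the operators $P,\bar P,Q,\bar Q$ act as multiplication by $-i(k,\ka)$, $-i(k,\bar\ka)$, $-i(\bar\ka,-k)$, $-i(\ka,-k)$, respectively. After integrating by parts, what we have to show is
\begin{equation}\label{id2}
    8\Delta_{t,\tau}\int\pw\,|U|^2=-\int\pw\,\big(|k\cdot\alpha+\bar\ka\cdot\beta|^2+|\ka\cdot\alpha-k\cdot\beta|^2\big).
\end{equation}
Neither side changes if $\tau,\zeta,\ka$ are multiplied by the same unimodular constant. So it is enough to check \eqref{id2} at a point where $\tau=s>0$.

Insert \eqref{lift}, using the frequency variable $\xi$ in $U$ and $\eta$ in $\bar U$. The integration in $x$ forces
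\[
    \xi=\si+k/2,\qquad\eta=\si-k/2,\qquad\si\in\R^n.
\]
Both sides of \eqref{id2} become integrals against $(2\pi)^{-n}\wh h(\xi)\overline{\wh h(\eta)}\,d\si$, and we show that the integrands agree for each $\si$. What remains of $\pw\,|U|^2$ is the Gaussian
\[
    \Gamma(\zeta)=(\pi s)^{-n}\exp\Big(-it\,\si\cdot k-\frac{s|k|^2}4-\frac{|\zeta-\tau\si|^2}{s}-i\re(\bar\ka\cdot\zeta)\Big).
\]
For every $\tau\neq0$, its integral over $\ZC^n$ is
\[
    Z=\exp\big(-it\,\si\cdot k-i\re(\tau\,\bar\ka\cdot\si)-|\tau|N\big),\qquad N:=\tfrac14(|k|^2+|\ka|^2).
\]
Set
\[
    A:=\si\cdot k,\qquad B:=\si\cdot\im\ka,\qquad\Theta:=N+i\si\cdot\re\ka.
\]

\smallskip

\noindent\textit{The left side.} At $\tau=s$, the exponent in $Z$ has gradient $(-iA,-\Theta,-iB)$ and Laplacian $-N/s$. Therefore
\begin{equation}\label{left}
    \Delta_{t,\tau}Z=-\big(A^2+B^2-\Theta^2+N/s\big)Z.
\end{equation}

\smallskip

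\noindent\textit{The right side.} Write $\langle F\rangle:=Z^{-1}\int F\,\Gamma\,d\zeta$. The integrand on the right side is $-Z\langle F_1F_1'+F_2F_2'\rangle$, where
\begin{align*}
    F_1&=k\cdot(\xi+\bar W)+i\bar\ka\cdot(\xi+W),&F_1'&=k\cdot(\eta+W)-i\ka\cdot(\eta+\bar W),\\
    F_2&=\ka\cdot(\xi+\bar W)-ik\cdot(\xi+W),&F_2'&=\bar\ka\cdot(\eta+W)+ik\cdot(\eta+\bar W).
\end{align*}
Completing the square in $\Gamma$ gives
\[
    \langle W\rangle=\si-\tfrac i2\ka,\qquad\langle\bar W\rangle=\si-\tfrac i2\bar\ka,\qquad
    \langle W_j\bar W_l\rangle-\langle W_j\rangle\langle\bar W_l\rangle=\frac{\delta_{jl}}s.
\]
The covariances of $W_j$ with $W_l$, and of $\bar W_j$ with $\bar W_l$, vanish. Consequently
\begin{align*}
    \langle F_1\rangle&=2(A+B+\Theta),&\langle F_1'\rangle&=2(A+B-\Theta),\\
    \langle F_2\rangle&=-2i(A-B+\Theta),&\langle F_2'\rangle&=2i(A-B-\Theta),
\end{align*}
and $\langle F_jF_j'\rangle=\langle F_j\rangle\langle F_j'\rangle+4N/s$ for $j=1,2$. Adding, we obtain
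\[
    \langle F_1F_1'+F_2F_2'\rangle=8\big(A^2+B^2-\Theta^2+N/s\big).
\]
Together with \eqref{left}, this proves \eqref{id2}.
\end{proof}

\begin{corollary}\label{subharmonic}
If $v$ is psh and $\nabla^2v\in L^\infty$, then $\int v|U_{t,\tau}|^2$ is a smooth subharmonic function of $(t,\tau)$ on $\{\tau\neq0\}$.
\end{corollary}

\begin{proof}
The function $v$ grows at most quadratically, so we may differentiate under the integral and integrate by parts. By \eqref{id},
\[
    8\Delta_{t,\tau}\int v|U|^2=\int\chi^*(Hv)\chi\geq0.\qedhere
\]
\end{proof}

\section{The estimate outside the exceptional set}

We need one fact from potential theory in $\R\times\ZC=\R^3$. Let $\nu_R$ be the uniform probability measure on the cylinder $\{|t|\leq R,\ |\tau|=1\}$, and let $q_0$ be the point $(t,\tau)=(0,1)$.

\begin{lemma}\label{harnack}
Let $R\geq2$. If $\Phi\geq0$ is smooth and superharmonic on $B(0,4R)\setminus\{\tau=0\}$, then
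\begin{equation}\label{harnackineq}
    \int\Phi\,d\nu_R\lesssim(\log R)\,\Phi(q_0).
\end{equation}
\end{lemma}

\begin{proof}
For $\e>0$, the function $\Phi+\e\log(4R/|\tau|)$, extended by $+\infty$ on the axis, is nonnegative and superharmonic on the whole ball. Letting $\e\to0$, we see that it suffices to prove \eqref{harnackineq} for functions with these two properties. By the Riesz decomposition theorem, such a function is the sum of a nonnegative harmonic function and a potential $\int\mathcal G(\cdot,q)\,d\mu(q)$, where $\mu\geq0$ and $\mathcal G$ is the Green function of $B(0,4R)$.

The cylinder contains $q_0$ and lies in $B(0,2R)$. So Harnack's inequality gives \eqref{harnackineq} for the harmonic part, and also for $\mathcal G(\cdot,q)$ when $|q|\geq3R$. When $|q|<3R$, we have $\mathcal G(q_0,q)\gtrsim R^{-1}$ by scaling. On the other hand, writing $q=(t',\tau')$ and integrating first in $t$,
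\[
    \int\mathcal G(\cdot,q)\,d\nu_R\lesssim\int\frac{d\nu_R}{|\cdot-\,q|}\lesssim\frac1R\int_0^{2\pi}\log\Big(2+\frac R{|e^{i\theta}-\tau'|}\Big)d\theta\lesssim\frac{\log R}R.
\]
So \eqref{harnackineq} holds for every $\mathcal G(\cdot,q)$, and we integrate in $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exceptional}]
Let $f$ be compactly supported with $\|f\|_2=1$, and let $u$ be as in \eqref{defS}. Define $U_{t,\tau}$ by \eqref{lift} with $\wh h=e^{|\xi|^2/2}\vp\wh f$, so that $\|h\|_2+\|\nabla h\|_2\lesssim1$. The function $u(\cdot,t)$ is entire. For $|\tau|=1$, expanding the square in \eqref{lift} gives
\[
    U_{t,\tau}(x,\zeta)=\pi^{-n/2}e^{-|\zeta|^2/2}\,u\big(x-i\re(\bar\tau\zeta),\,t\big).
\]
The last factor is harmonic in $X$. By the mean value property,
\begin{equation}\label{recover}
    |u(a,t)|^2\lesssim\int_{B_a}|U_{t,\tau}|^2\qquad(a\in\Z^n,\ |\tau|=1).
\end{equation}
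The balls $B_a$ are disjoint, so \eqref{recover} and \eqref{moments} already give \eqref{key} for $\La=1$ with $\Om=\varnothing$.

In general, take $V$ and $\Om$ from Proposition \ref{obstacle}, and suppose that $f$ vanishes on $\Om$. Since $0\leq g\leq2\log R+2R^{-2}|\zeta|^2$, it follows from \eqref{moments} that
\[
    0\leq\int g|U_{t,\tau}|^2\leq C_0\log R\qquad(0<|\tau|\leq4R).
\]
By Proposition \ref{obstacle}(a) and Corollary \ref{subharmonic}, the function
\[
    \Phi(t,\tau):=C_0\log R-\int(g-V)|U_{t,\tau}|^2
\]
is superharmonic off the axis. For $0<|\tau|\leq4R$ it satisfies
\begin{equation}\label{sandwich}
    0\leq\int V|U_{t,\tau}|^2\leq\Phi(t,\tau)\leq C_0\log R+\int V|U_{t,\tau}|^2.
\end{equation}

We first bound $\Phi(q_0)$. By \eqref{lift}, $U_{0,1}(X)=\int f(x')\Psi(X-(x',0))\,dx'$, where $\Psi$ is a Schwartz function on $\R^{3n}$ that depends only on $\vp$. The Cauchy-Schwarz inequality gives
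\[
    |U_{0,1}(X)|^2\lesssim\int_{\R^n\setminus\Om}|f(x')|^2\,(1+|X-(x',0)|)^{-3n-3}\,dx'.
\]
Hence $\int V|U_{0,1}|^2\lesssim1$ by Proposition \ref{obstacle}(d), and \eqref{sandwich} gives $\Phi(q_0)\lesssim\log R$.

Next, for $|\tau|=1$, Proposition \ref{obstacle}(b), \eqref{recover} and \eqref{sandwich} give
\[
    \La\sum_{a\in E}|u(a,t)|^2\lesssim\int V|U_{t,\tau}|^2\leq\Phi(t,\tau).
\]
We integrate this against $\nu_R$ and apply Lemma \ref{harnack}:
\[
    \La\sum_{a\in E}S_Rf(a)^2\lesssim\int\Phi\,d\nu_R\lesssim(\log R)\,\Phi(q_0)\lesssim(\log R)^2.
\]
This is \eqref{key}.
\end{proof}

\section{Appendix A: Proof of Lemma \ref{reduction}}

The argument is standard; see for instance \cite{Seeger} and \cite{LRS} for reductions of this type. With the substitution $r=t^2/2$,
\[
    G^\la f=c_\la\Big(\int_0^\infty\Big|m\Big(\frac{|D|^2}{2r}\Big)f\Big|^2\,\frac{dr}r\Big)^{1/2},\qquad m(\theta):=\theta(1-\theta)_+^{\la-1}.
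\]
A dyadic partition of unity gives, for $\theta\geq0$,
\[
    m(\theta)=m_0(\theta)+\sum_{R=4,8,16,\dots}R^{1-\la}\psi_R(R(1-\theta)).
\]
Here $m_0\in C_c^\infty(\R)$ and $m_0(0)=0$. The functions $\psi_R$ are supported in $[1/2,2]$, and their derivatives of each order are bounded uniformly in $R$. The term $m_0$ produces a classical Littlewood-Paley $g$-function, which is bounded on $L^p$.

Fix $R$, write $\psi=\psi_R$, and let $K_r$ be the kernel of the multiplier $\psi(R(1-\frac{|\xi|^2}{2r}))$. Put
\[
    G_kf:=\Big(\int_{4^k}^{4^{k+1}}|K_r*f|^2\,\frac{dr}r\Big)^{1/2},\qquad Gf:=\Big(\sum_{k\in\Z}(G_kf)^2\Big)^{1/2}.
\]
It suffices to prove that
\begin{equation}\label{goal}
    \|Gf\|_p\lesssim(\log R)\,R^{\gamma(p)-\frac12+\e}\|f\|_p.
\end{equation}
Indeed, after multiplication by $R^{1-\la}$ this is summable in $R$ when $\e<\la-\frac12-\gamma(p)$.

\smallskip

\noindent\textit{One frequency scale.} For $1\leq r\leq4$ we have $\vp=1$ on the support of $\wh K_r$. Fourier inversion for $\psi$ gives
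\[
    K_r*f(x)=\frac1{2\pi R}\int_\R c(r,t)\,e^{irt}u(x,t)\,dt,\qquad c(r,t):=r\,\wh\psi(rt/R),
\]
and $|c|+|\partial_rc|\lesssim(1+|t|/R)^{-n-1}$. Write $c(r,t)=c(1,t)+\int_1^r\partial_\rho c(\rho,t)\,d\rho$. By Minkowski's inequality in $\rho$ and Plancherel's theorem in $r$,
\[
    G_0f(x)\lesssim\frac1R\big\|(1+|t|/R)^{-n-1}u(x,t)\big\|_{L^2_t}\lesssim R^{-1/2}\sum_{j\geq0}2^{-jn}S_{2^jR}f(x).
\]
By \eqref{Sbound}, the $L^p$ operator norm of $G_0$ is $O(R^{\gamma(p)-\frac12+\e})$. By scaling, the same holds for every $G_k$. Moreover $G_kf=G_k\Pi_kf$, where $\Pi_k$ is a smooth projection to frequencies comparable to $2^k$. Interpolation between $p=2$ and $p=\infty$ gives $\sum_k\|\Pi_kf\|_p^p\lesssim\|f\|_p^p$. Therefore
\begin{equation}\label{supk}
    \big\|\sup_kG_kf\big\|_p\leq\Big(\sum_k\|G_k\Pi_kf\|_p^p\Big)^{1/p}\lesssim R^{\gamma(p)-\frac12+\e}\|f\|_p.
\end{equation}

\smallskip

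\noindent\textit{All frequency scales.} Let $\cM$ be the Hardy-Littlewood maximal operator, and let $F^\sharp$ be the sharp maximal function of $F$. We claim that
\begin{equation}\label{sharp}
    (Gf)^\sharp\lesssim(\log R)\,\cM\big(\sup_kG_kf\big)+R^{-1/2}\cM(|f|^2)^{1/2}.
\end{equation}
Plancherel's theorem gives $\|Gf\|_2\lesssim R^{-1/2}\|f\|_2$. For $4^k\leq r\leq4^{k+1}$, integration by parts gives
\begin{equation}\label{kernel}
    |K_r(x)|+2^{-k}|\nabla K_r(x)|\lesssim R^{n+1}2^{kn}(1+2^k|x|)^{-n-1}.
\end{equation}
Let $B\subset\R^n$ be a ball of radius $\ell$ containing $x$. We divide the integers $k$ into three ranges.

\noindent$\bullet$ Suppose $2^k\ell<R^{-n-2}$. By \eqref{kernel}, $G_kf$ differs from $G_kf(x)$ on $B$ by $O(R^{n+1}2^k\ell\,\cM f(x))$. These errors sum to $O(R^{-1}\cM f(x))$.

\noindent$\bullet$ Suppose $2^k\ell>R^{n+2}$. By \eqref{kernel}, $G_k(f\Id_{\R^n\setminus2B})\lesssim R^{n+1}(2^k\ell)^{-1}\cM f(x)$ on $B$, and these bounds also sum to $O(R^{-1}\cM f(x))$. By the $L^2$ estimate, the average of $G(f\Id_{2B})$ over $B$ is $O(R^{-1/2}\cM(|f|^2)(x)^{1/2})$.

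\noindent$\bullet$ There are $O(\log R)$ other values of $k$. For each of them, the average of $G_kf$ over $B$ is $O(\cM(\sup_kG_kf)(x))$.

Let $c_B$ be the $\ell^2$ norm of the numbers $G_kf(x)$ over the first range. By the triangle inequality in $\ell^2$, the average of $|Gf-c_B|$ over $B$ is bounded by the right side of \eqref{sharp} at $x$. This proves the claim.

The Fefferman-Stein inequality \cite[Chapter IV]{Stein93} states that $\|F\|_p\lesssim\|F^\sharp\|_p$ for $F\in L^2$ and $2\leq p<\infty$. Since $p>2$, the operator $\cM$ is bounded on both $L^p$ and $L^{p/2}$. So \eqref{sharp} and \eqref{supk} imply \eqref{goal}. \qed

\end{document}
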